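\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator\grade{grade}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Spin{Spin}
\DeclareMathOperator\NL{NL}

\begin{document}

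\title{Linkage of Gorenstein ideals of deviation two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to the question of whether every Gorenstein ideal of deviation two is licci, and we locate the first grade with a prime counterexample to within one. In a regular local $\CC$-algebra, such an ideal is licci if it has grade at most seven and is generically a complete intersection. In every grade from nine on, there is a prime counterexample generated by quadrics. The positive result is proved with higher structure maps for the affine Lie algebra of type $E_8$. The counterexamples come from spinors in dimension eleven.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The \emph{deviation} of an ideal $I$ in a regular local ring $R$ is its minimal number of generators minus its grade. We call $I$ \emph{Gorenstein} if $R/I$ is Gorenstein, and \emph{licci} if a finite chain of links joins it to a complete intersection. Kunz showed in \cite{Kunz} that no Gorenstein ideal has deviation one. Deviation two is therefore the first place to look for Gorenstein ideals other than complete intersections.

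In grade 3 these ideals are generated by five pfaffians, and they are licci \cite{Watanabe,BE}. In grade 4, work of Herzog and Miller \cite{HM} and of Vasconcelos and Villarreal \cite{VV} shows that they are hypersurface sections of the grade 3 examples, provided they are generically complete intersections. More recently, grade 4 Gorenstein ideals with up to eight generators were treated in characteristic zero in \cite{CGNW}. In higher grade there are new examples, the best known being those of Huneke and Ulrich \cite{HU85}, whose resolutions were found by Kustin \cite{Kustin}. These too are licci. Out of this work grew the question: \emph{is every Gorenstein ideal of deviation two licci?} To our knowledge it has remained open.

One difficulty is that Koszul homology, a standard obstruction to being licci, says nothing here. A Gorenstein ideal of deviation two is linked to an almost complete intersection, so by \cite{AH} and \cite{Huneke} every ideal in its linkage class has Cohen-Macaulay Koszul homology.

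The goal of this paper is to answer the question. Theorems~\ref{thm:nine} and \ref{thm:seven} give the following.

\begin{thm*}
Consider Gorenstein ideals of grade $c$ and deviation two in regular local $\CC$-algebras.
\begin{enumerate}
\item For every $c\geq 9$, there is such an ideal which is prime and not licci.
\item For $c\leq 7$, every such ideal which is generically a complete intersection is licci.
\end{enumerate}
\end{thm*}

We do not decide the case $c=8$.

Our starting point is an idea of Guerrieri, Ni, and Weyman \cite{GNW}. They extend the generators of a grade 3 perfect ideal to a \emph{higher structure map}, defined on a fundamental representation of a Kac-Moody Lie algebra. Links become the action of the corresponding group, and the ideal is licci exactly when this map is nonzero modulo the maximal ideal. The diagram expected to govern grade $c$, deviation $d$, and type $t$ is $T_{c-1,d+1,t+1}$; see \cite{GNW,GNW-models}. For Gorenstein ideals of deviation two this is $E_{c+2}$.

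The construction in \cite{GNW} depends on a generic ring for resolutions of length three, so it is not available to us. For $c=7$, where the diagram is affine, we instead build the higher structure map by gluing on the complement of $V(I)$. Away from its zeros, this map defines a family of $E_8$-bundles on the projective line. At an isolated zero, we use the Gorenstein property to attach to each singular point of the family a simple Lie superalgebra of superdimension 248. By Kac's classification it has no odd part, and it follows that there was no zero after all. This differs from grade 3, where non-licci perfect ideals appear as soon as the diagram is not of finite type \cite{CVW}.

For $c=9$, where the diagram is $E_{11}$, we use the idea in the opposite direction. The square of the maximal ideal in three variables is not licci, and in \cite{GNW} this is reflected in a grading which forces all entries of its higher structure map to be quadrics. The same numerical coincidence occurs for the eleven quadrics defining the ``pure spinors'' of eleven-dimensional supergravity. That variety, its desingularization, and its Gorenstein property are known in mathematical physics \cite{BN,Movshev,EHSW,HS}, and the numerical obstruction is due to Huneke and Ulrich \cite{HU87}. Our contribution to (1) is to bring the two together. We include full proofs, and we also compute the sum of all ideals in the linkage class.

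We collect background in \S\ref{sec:bg}. In \S\ref{sec:NL} we define the non-licci ideal in arbitrary grade, and in \S\ref{sec:nine} we use it to prove (1). Higher structure maps in grade seven are constructed in \S\ref{sec:HSM}, and (2) is proved in \S\ref{sec:seven}. We discuss what remains in \S\ref{sec:conclusion}.

\begin{assumption}
Every ring in this paper contains $\CC$.
\end{assumption}

\section{Background}\label{sec:bg}

\subsection{Linkage}\label{sec:bg-link}
Fix $c\geq 2$ and let $R$ be a regular domain. We call an ideal $I$ \emph{admissible} if $\grade I\geq c$ and $R/I$ has a finite free resolution $\mb F$ of length at most $c$ with $F_0=R$. The unit ideal, which has infinite grade, is allowed. A \emph{link} of $I$ is an ideal $(\alpha):I$, where $\alpha=\alpha_1,\dots,\alpha_c\in I$ and $\grade(\alpha)\geq c$.

Let $\mb K$ be the Koszul complex on $\alpha$ and $\psi\colon\mb K\to\mb F$ a comparison map. By \cite{PS}, the dual of the mapping cone of $\psi$ yields a resolution $\mb F'$ of $R/((\alpha):I)$ of length at most $c$, with
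\begin{equation}\label{eq:cone}
F_0'=R,\qquad F_1'=K_1\oplus(F_c^*\otimes K_c),\qquad F_c'=F_1^*\otimes K_c .
\end{equation}
Thus links are admissible. If $R$ is local, then $(\alpha):((\alpha):I)=I$, and $I$ is licci exactly when its linkage class contains the unit ideal.

\begin{lem}\label{lem:basechange}
Let $R\to S$ be a homomorphism of regular domains. If $\grade IS\geq c$, then $\mb F\otimes S$ resolves $S/IS$. If moreover $\grade(\alpha)S\geq c$, then $((\alpha):I)S=(\alpha)S:IS$.
\end{lem}
\begin{proof}
The complex $\mb F\otimes S$ has length at most $c$ and is split exact away from $V(IS)$, so it is acyclic by the acyclicity lemma. For the second claim, $\psi\otimes S$ is a comparison map over $S$, and the resolution it produces is $\mb F'\otimes S$.
\end{proof}

Suppose now that $R$ is local, that $I=(f_1,\dots,f_{c+2})$ is perfect of grade $c$, and that $\alpha=f_1,\dots,f_c$ is a regular sequence. The Koszul complex on $f$ is quasi-isomorphic to the Koszul complex on $f_{c+1},f_{c+2}$ over $R/(\alpha)$. So its homology $H_j(f)$ vanishes for $j>2$, and
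\begin{equation}\label{eq:H2}
H_2(f)\xrightarrow{\ \sim\ }((\alpha):I)/(\alpha),\qquad \textstyle\sum_{i<j}\xi_{ij}\,e_i\wedge e_j\mapsto \xi_{c+1,c+2}.
\end{equation}
This is the canonical module of $R/I$. If $I$ is Gorenstein, it is isomorphic to $R/I$.

\subsection{The affine Lie algebra of type $E_8$}\label{sec:bg-lie}
Let $\mf e$ be the simple Lie algebra of type $E_8$, and $G=\operatorname{Aut}\mf e$. The vertex on the short arm of the diagram gives a grading $\mf e=\bigoplus_{i=-3}^3\mf e_i$, in which $\mf e_0,\mf e_1,\mf e_2,\mf e_3$ have dimensions $64,56,28,8$. We grade $\mf g=\mf e[s,s^{-1}]$ by setting $\deg s=-3$. Then $\mf g_j\cong\bigoplus_{i\equiv j\ (3)}\mf e_i$, and these are the three summands of the familiar decomposition $\mf e=\mf{sl}_9\oplus\bigwedge^3\CC^9\oplus\bigwedge^6\CC^9$.

Let $L$ be the basic representation of the central extension of $\mf g$. It is irreducible and integrable, and it is generated by a vector $v$ whose span has stabilizer $\mf e[s]$. Placing $v$ in degree zero, we have $L=\bigoplus_{j\geq0}L_j$ with each $L_j$ finite-dimensional. The space $L_0$ is a nine-dimensional representation of $\mf g_0$, which we call $F^*$. For a ring $R$ we put $\widehat L(R)=\prod_j(L_j\otimes R)$.

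The group $\SL(F)$ is transitive on the nonzero vectors $f\in F^*$. So the stabilizer $\mf p_f\subset\mf g$ of $\CC f$ is a conjugate of $\mf e[s]$. Write $\iota_f$ for contraction, and $Z_j=\ker\iota_f\subseteq\bigwedge^jF$. The graded components are as follows.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
j & <0 & 0 & 1 & 2 & 3 & >3\\ \hline
\mf g_j & \mf g_j & \mf{sl}(F) & \bigwedge^3F & \bigwedge^6F & \mf{sl}(F) & \mf g_j\\
\mf p_{f,j} & \mf g_j & \ker(\mf{sl}(F)\to F^*/\CC f) & Z_3 & Z_6 & Z_1\otimes f & 0
\end{array}
\end{equation}
Indeed, $\mf p_{v,j}=\mf e_j$ for $j=1,2,3$, and the listed spaces are the only subspaces of dimensions $56,28,8$ stable under $\mf p_{f,0}$. This also shows that $\mf g_1$ is $\bigwedge^3F$ and not its dual.

The bracket $\mf g_1\otimes\mf g_1\to\mf g_2$ is a nonzero multiple of the wedge product. Since $Z_3$ kills $f$, the surjection $\mf g_1\otimes L_0\to L_1$ kills the Cartan component. Hence we may identify $L_1=\bigwedge^2F$ in such a way that $x\cdot f=\iota_fx$ for $x\in\mf g_1$. We always write an element of $\widehat L(R)$ as $w=f+\xi+\cdots$, with $f\in F^*\otimes R$ and $\xi\in\bigwedge^2F\otimes R$.

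\subsection{The homogeneous space}\label{sec:bg-Gr}
Let $\Gr=G(\!(s^{-1})\!)/G[s]$ be Kashiwara's thick affine Grassmannian \cite{Kashiwara}. We use two standard descriptions of this scheme.
\begin{itemize}
\item The map $g\mapsto[gv]$ embeds $\Gr$ as a closed subscheme of $\mb P(\widehat L)$, cut out by the Pl\"ucker relations; see \cite{Kato} and \cite[\S2.3]{GNW}.
\item A map $T\to\Gr$ is a $G$-bundle on $\mb P^1_T$ together with a trivialization on the formal neighborhood of $s=\infty$; see \cite{BFG}. For the point $[gv]$, the sections of the adjoint bundle over $\mb A^1=\Spec\CC[s]$ are $\Ad(g)\mf e[s]$.
\end{itemize}
The group $N(R)=\exp\prod_{j>0}(\mf g_j\otimes R)$ acts on $\widehat L(R)$. The set $N\cdot F^*$ contains the cone over the big cell, which is dense. Therefore
\begin{equation}\label{eq:plucker}
\iota_f\xi=0
\end{equation}
holds for every $w$ satisfying the Pl\"ucker relations.

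\section{The non-licci ideal in arbitrary grade}\label{sec:NL}

\begin{definition}
For an admissible ideal $I$ in a regular local ring, let $\NL(I)$ be the sum of all ideals in the linkage class of $I$.
\end{definition}

This ideal is invariant under linkage, and $I$ is licci if and only if $\NL(I)=(1)$. The notation is borrowed from \cite{GNW}, where the image of the higher structure map plays this role in grade 3. To compute it we use the generic links of Huneke and Ulrich \cite{HU87,HU88}, and the arguments of this section are close to theirs.

Let $R$ be a regular domain and $I$ an admissible ideal with resolution $\mb F$. Start with $(R^{(0)},I^{(0)},\mb F^{(0)})=(R,I,\mb F)$. To obtain $R^{(j+1)}$, adjoin to $R^{(j)}$ a matrix $Y^{(j)}$ of indeterminates with $c$ columns and $\operatorname{rank}F_1^{(j)}$ rows. Put
\[
\alpha^{(j)}=d_1^{(j)}Y^{(j)},\qquad I^{(j+1)}=(\alpha^{(j)}):I^{(j)}R^{(j+1)},
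\]
and let $\mb F^{(j+1)}$ be the resolution \eqref{eq:cone}. We have $\grade(\alpha^{(j)})\geq c$, because after inverting any entry of $d_1^{(j)}$, the sequence $\alpha^{(j)}$ can replace a row of indeterminates. Let $\mf n(\mb F)\subseteq R$ be the ideal generated by the coefficients of the entries of all the $d_1^{(j)}$, viewed as polynomials in the $Y^{(i)}$.

We say that a set $\mc C$ of admissible ideals is \emph{closed under general links} if the following holds. For every $J\in\mc C$ and every row $p$ of generators of $J$, there is a Zariski dense set of complex matrices $y$ for which $\grade(py)\geq c$ and $(py):J\in\mc C$. A whole linkage class has this property, by prime avoidance.

\begin{prop}\label{prop:NL}
Let $S$ be a regular local $R$-algebra with $\grade IS\geq c$. Let $\mc C$ be a subset of the linkage class of $IS$ which contains $IS$ and is closed under general links. Then
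\[
\NL(IS)=\mf n(\mb F)S=\sum_{J\in\mc C}J .
\]
\end{prop}
\begin{proof}
Given a chain of links starting at $IS$, send each $Y^{(j)}$ in turn to a matrix over $S$ expressing the $j$-th linking sequence. By Lemma~\ref{lem:basechange}, $I^{(j)}$ specializes to the $j$-th ideal of the chain. Thus $\NL(IS)\subseteq\mf n(\mb F)S$.

Let $\mf c=\sum_{J\in\mc C}J\subseteq\NL(IS)$. By induction on $j$ and Lemma~\ref{lem:basechange}, $I^{(j)}$ specializes to a member of $\mc C$ for a dense set of complex values of $Y^{(0)},\dots,Y^{(j-1)}$. So each entry of $d_1^{(j)}$, read as a polynomial with coefficients in the vector space $S/\mf c$, vanishes on a dense set. Its coefficients are therefore zero, and $\mf n(\mb F)S\subseteq\mf c$.
\end{proof}

The next lemma is a form of the numerical obstruction in \cite[\S5]{HU87}.

\begin{lem}\label{lem:graded}
Let $R$ be a graded polynomial ring and $\mb F$ a graded resolution. If $F_1$ is generated in degree $a$ and $F_c$ in degree $(c-1)a$, then $\mf n(\mb F)$ is generated by forms of degree $a$.
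\end{lem}
\begin{proof}
Give the $Y^{(j)}$ degree zero, and use homogeneous comparison maps. Then $K_c$ is generated in degree $ca$. By \eqref{eq:cone}, the hypothesis passes from $\mb F^{(j)}$ to $\mb F^{(j+1)}$.
\end{proof}

\begin{lem}\label{lem:section}
Let $I$ be admissible in a regular local ring $(R,\mf m)$. If $(I,x)\subset R[x]_{(\mf m,x)}$ is licci, then so is $I$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:NL} we may assume that $R$ is complete and work in $S=R[[x]]$. Suppose $I$ is not licci. Let $\mc C$ consist of the ideals in the class of $(I,x)$ having the form $(J,y)$, where $J\subset R$ is in the class of $I$ and $y$ is a nonunit outside $(\mf m,x^2)$.

Let $\alpha_1,\dots,\alpha_{c+1}$ be general combinations of generators of such an ideal. Then $\alpha_{c+1}\notin(\mf m,x^2)$. Hence $(J,y)=(J,\alpha_{c+1})$, and $R\to S/(\alpha_{c+1})$ is an isomorphism. The link by $\alpha$ is thus $(J',\alpha_{c+1})$ for a link $J'$ of $J$. So $\mc C$ is closed under general links. Its members are proper ideals, and Proposition~\ref{prop:NL} gives $\NL((I,x))\neq(1)$.
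\end{proof}

\section{A Gorenstein ideal of grade nine}\label{sec:nine}

\subsection{Construction}
Let $V=\CC^{11}$ with a nondegenerate quadratic form, and let $\Delta$ be the 32-dimensional spin representation of $\Spin(V)$. Write $V_\nu$ for the irreducible representation with highest weight $\nu$; all of these are self-dual. We use the weights
\[
\omega_1=(1,0,0,0,0),\qquad\omega_2=(1,1,0,0,0),\qquad\omega_5=\tfrac12(1,1,1,1,1),
\]
so that $V_{\omega_1}=V$, $V_{\omega_2}=\bigwedge^2V$, and $V_{\omega_5}=\Delta$. There are classical decompositions
\begin{equation}\label{eq:spin}
\Sym^2\Delta=V_{2\omega_5}\oplus V_{\omega_2}\oplus V_{\omega_1},\qquad V\otimes\Delta=V_{\omega_1+\omega_5}\oplus\Delta .
\end{equation}
Throughout this section $R=\Sym\Delta^*$, $\mf m$ is its ideal of variables, and $I$ is the ideal generated by the eleven quadrics $V_{\omega_1}\subset R_2$. Explicitly, these are
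\[
\lambda\mapsto\langle\lambda,u\cdot\lambda\rangle\qquad(u\in V),
\]
where the dot is Clifford multiplication and $\langle\ ,\ \rangle$ is the invariant form on $\Delta$. They are the coordinates of an equivariant quadratic map $\gamma\colon\Delta\to V$.

\subsection{Proof that $I$ is Gorenstein}
Let $W\subset V$ be the isotropic plane spanned by the two highest weight spaces, and $P$ its stabilizer. The variety $Y=\Spin(V)/P$ has dimension 15. The subspace $E=\{\lambda:W\cdot\lambda=0\}$ has the eight weights $\frac12(1,1,\pm1,\pm1,\pm1)$. The unipotent radical of $P$ acts trivially on it, and it is the spin representation of $\Spin_7\subset P$.

This representation has an invariant quadratic form, giving a vector of weight $\omega_2$ in $\Sym^2E$, and its harmonic polynomials of each degree are irreducible. Hence
\begin{equation}\label{eq:SymE}
\Sym^nE=\bigoplus_{a+2b=n}E_{a\omega_5+b\omega_2},
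\end{equation}
where $E_\nu$ is the irreducible $P$-module with highest weight $\nu$. Let $\mc E$ be the vector bundle on $Y$ with fiber $E$. Its total space $\widetilde X$ has a proper map to $\Delta$, with image $X$. Let $B$ be the coordinate ring of $X$.

\begin{prop}\label{prop:B}
We have $B_n=\bigoplus_{a+2b=n}V_{a\omega_5+b\omega_2}$. The ring $B$ is a Gorenstein domain of dimension $23$, and $\omega_B\cong B(-16)$.
\end{prop}
\begin{proof}
By \eqref{eq:SymE} and the Borel-Weil-Bott theorem, $\Sym^n\mc E^*$ has no higher cohomology, and its global sections are $\bigoplus_{a+2b=n}V_{a\omega_5+b\omega_2}$. They contain $B_n$, which is dual to the subrepresentation of $\Sym^n\Delta$ generated by $\Sym^nE$. That subrepresentation has a highest weight vector of each weight in \eqref{eq:SymE}. So $B=H^0(\widetilde X,\mc O)$, and in particular $B$ is a normal domain.

The projection $\Sym^2\Delta\to\bigwedge^2V$ maps $\Sym^2E$ onto the line $\bigwedge^2W$, as one sees from the weights. A general $\lambda\in E$ thus determines $W$, and $\widetilde X\to X$ is birational. Therefore $X$ has dimension $15+8$ and rational singularities. By \cite[Ch.~I, \S3]{KKMS}, it is Cohen-Macaulay and $\omega_B=H^0(\widetilde X,\omega_{\widetilde X})$. Since $\mc E$ has rank 8, this says
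\[
(\omega_B)_{n+8}=H^0(Y,\ \omega_Y\otimes\det\mc E^*\otimes\Sym^n\mc E^*).
\]
The roots of the unipotent radical of $P$ add up to $8\omega_2$, and the weights of $E$ add up to $4\omega_2$. So the right side is the sum of the $V_{a\omega_5+(b-4)\omega_2}$ with $a+2b=n$ and $b\geq4$, which is $B_{n-8}$. Thus $\omega_B$ and $B(-16)$ have the same Hilbert function. As $\omega_B$ is torsion-free, a nonzero element of degree 16 defines an isomorphism between them.
\end{proof}

\begin{prop}\label{prop:quadrics}
$B=R/I$.
\end{prop}
\begin{proof}
Since $V_{\omega_1}$ does not occur in $B_2$, there is a surjection $A=R/I\to B$, and it is bijective in degrees at most 2.

We claim that $V_{\omega_1}\otimes R_1\to R_3$ is injective. By \eqref{eq:spin} there are two summands to check. The map is nonzero on the Cartan component because $R$ is a domain. The image of the other summand is spanned by the coordinates of $\lambda\mapsto\gamma(\lambda)\cdot\lambda$. If $\lambda$ is the sum of a highest and a lowest weight vector, then $\gamma(\lambda)$ is a nonzero vector of weight zero. Such a vector is not isotropic, so $\gamma(\lambda)\cdot\lambda\neq0$. This proves the claim. Using Weyl's dimension formula for $B_3=V_{3\omega_5}\oplus V_{\omega_5+\omega_2}$, we get
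\[
\dim A_3=5984-352=4224+1408=\dim B_3 .
\]

For higher degrees we adapt Kostant's argument with the Casimir operator $\Omega=\sum X_iX^i$, which acts on $V_\nu$ by $\kappa(\nu)=(\nu,\nu+2\rho)$. On $A$ we have
\[
\Omega(pq)=\Omega(p)q+p\,\Omega(q)+2D(p,q),\qquad D(p,q)=\sum X_i(p)X^i(q),
\]
and $D$ is a derivation in each argument. If the product of subrepresentations $V_\mu$ and $V_\nu$ is a quotient of $V_{\mu+\nu}$, then $D(p,q)=(\mu,\nu)pq$ on them.

Let $M=V_{\omega_2}\subset A_2$, and take $\ell,\ell'\in A_1$ and $q,q'\in M$. Then
\[
D(\ell,\ell')\equiv(\omega_5,\omega_5)\ell\ell'\bmod M,\qquad D(q,\ell)=(\omega_2,\omega_5)q\ell,\qquad D(q,q')=(\omega_2,\omega_2)qq'.
\]
The first formula holds because $A_2/M=V_{2\omega_5}$. The second holds because $A_3=B_3$ and $3\omega_5$ is not a weight of $M\otimes A_1$. The third follows from the second by the Leibniz rule, since $2(\omega_2,\omega_5)=2=(\omega_2,\omega_2)$.

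It follows that $\Omega$ acts on $M^bA_a/M^{b+1}A_{a-2}$ by the scalar $\kappa(a\omega_5+b\omega_2)$. This space is a quotient of $\Sym^aA_1\otimes\Sym^bM$, where $V_{a\omega_5+b\omega_2}$ occurs once and every other summand has a smaller value of $\kappa$. Summing over $a+2b=n$ gives $\dim A_n\leq\dim B_n$.
\end{proof}

So $I$ is a Gorenstein prime of grade $32-23=9$. Since $\omega_R=R(-32)$, the minimal free resolution of $R/I$ has the form
\begin{equation}\label{eq:res}
\mb F\colon\quad 0\to R(-16)\to F_8\to\cdots\to F_2\to R^{11}(-2)\to R .
\end{equation}

\subsection{The linkage class}

\begin{thm}\label{thm:nine}
For every $c\geq9$, there is a Gorenstein prime ideal of grade $c$ in a polynomial ring over $\CC$ which is minimally generated by $c+2$ quadrics, and whose localization at the origin is not licci.
\end{thm}
\begin{proof}
Add to $I$ a further $c-9$ quadrics, each the sum of the squares of three new variables. The quotient is a tensor product of Gorenstein domains over $\CC$, so it is a Gorenstein domain. By \eqref{eq:res}, the last module in its resolution is generated in degree $16+2(c-9)=2(c-1)$. By Lemma~\ref{lem:graded} and Proposition~\ref{prop:NL}, the non-licci ideal at the origin is generated by quadrics. Hence it is proper.
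\end{proof}

We can say exactly which quadrics occur.

\begin{prop}\label{prop:m2}
For the resolution \eqref{eq:res} we have $\mf n(\mb F)=\mf m^2$.
\end{prop}
\begin{proof}
The ideal $\mf n=\mf n(\mb F)$ is generated by quadrics. It is stable under $\Spin(V)$, since $\mf n_{\mf m}=\NL(I_{\mf m})$. It contains $V_{\omega_1}$, and we check the other two summands in \eqref{eq:spin}.

The product $\bigwedge^9\Tor_1^R(B,B)\to\Tor_9^R(B,B)=B(-16)$ is an isomorphism at the generic point of $X$. It therefore restricts to a nonzero equivariant map $\bigwedge^9V_{\omega_1}\to B_2$, whose image is $V_{\omega_2}$. For general $\alpha_i\in V_{\omega_1}$, it sends $\alpha_1\wedge\dots\wedge\alpha_9$ to the class of the entry of $\psi_9$, which belongs to $(\alpha):I$. So $V_{\omega_2}\subset\mf n$.

Let $\lambda\in X$ be a highest weight vector. The quadric indexed by $u\in V$ is singular at $\lambda$ exactly when $u\cdot\lambda=0$. Such $u$ form an isotropic subspace, of dimension at most 5. So at $\lambda$ the ideal $I$ contains six elements of a regular system of parameters. Modulo these it is Gorenstein of grade 3, hence licci by \cite{Watanabe}. Adding the six elements to each linking sequence shows that $I$ is licci at $\lambda$. Thus $\mf n$ does not vanish at $\lambda$. Both $V_{\omega_1}$ and $V_{\omega_2}$ vanish there, so $V_{2\omega_5}\subset\mf n$.
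\end{proof}

\begin{cor}\label{cor:many}
Let $S$ be a local ring of a smooth complex variety, and $\mf a\subset S$ a proper ideal of grade at least $9$ with at most $32$ generators. Then $\mf a^2=\NL(J)$ for some Gorenstein ideal $J\subset S$ of grade $9$ and deviation two. In particular, such ideals form uncountably many linkage classes in $\CC[x_1,\dots,x_9]_{(x_1,\dots,x_9)}$.
\end{cor}
\begin{proof}
Generators of $\mf a$ give a homomorphism $R\to S$ with $\mf mS=\mf a$. Compose it with a general element of $\GL(\Delta)$. Kleiman's transversality theorem \cite{Kleiman}, applied on $\Delta\setminus\{0\}$, gives $\grade IS\geq9$. Then $\mb F\otimes S$ is a minimal resolution of $S/IS$, and $\NL(IS)=\mf a^2$ by Propositions~\ref{prop:NL} and \ref{prop:m2}. For the last claim, let $\mf a$ be generated by eight independent linear forms and the square of a ninth. The span of the eight forms is determined by $\mf a^2$.
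\end{proof}

\section{Higher structure maps in grade seven}\label{sec:HSM}

In this section $R$ is a regular local ring and $I=(f_1,\dots,f_9)$ is a Gorenstein ideal of grade 7. We choose a basis $e_1,\dots,e_9$ of the space $F$ from \S\ref{sec:bg-lie}, and view $f$ as an element of $F^*\otimes R$. We also fix a cycle $\xi\in\bigwedge^2F\otimes R$ generating $H_2(f)\cong R/I$.

\subsection{Construction}
The open set $U_0=\Spec R\setminus V(I)$ is covered by the $U_i=\Spec R_{f_i}$, $1\leq i\leq9$. Since $\grade I=7$, we have $H^0(U_0,\mc O)=R$ and $H^p(U_0,\mc O)=0$ for $1\leq p\leq5$. On $U_0$ the vector $f$ is nowhere zero, so the spaces in \eqref{eq:table} become vector bundles, and there are exact sequences
\[
0\to Z_j\to{\textstyle\bigwedge^j}F\otimes\mc O\xrightarrow{\ \iota_f\ }Z_{j-1}\to0 .
\]
On $U_i$ these are split by wedging with $a_i=e_i/f_i$. Up to sign, the connecting maps are therefore multiplication by the class $\epsilon\in H^1(U_0,Z_1)$ of the cocycle $(a_i-a_k)$. Iterating, we obtain isomorphisms
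\begin{equation}\label{eq:cohZ}
\epsilon^p\colon H_{j-p}(f)\xrightarrow{\ \sim\ }H^p(U_0,Z_j)\qquad(1\leq p\leq5),
\end{equation}
where both sides are zero if $j<p$.

\begin{prop}\label{prop:exist}
There is an element $w=f+\xi+\cdots\in\widehat L(R)$ whose restriction to each $U_i$ is $n_if$, for some $n_i\in N(R_{f_i})$ such that $\log n_i$ has degree one part $a_i\wedge\xi$. In particular, $w$ satisfies the Pl\"ucker relations.
\end{prop}
\begin{proof}
Begin with $n_i=\exp(a_i\wedge\xi)$. Then $n_if=f+\xi+\cdots$ for all $i$. Suppose that the $n_if$ agree on overlaps in degrees less than $j$, where $j\geq2$. Write $n_k^{-1}n_i=\cdots\exp(y_2)\exp(y_1)$ with $y_l$ of degree $l$. We find successively that $y_lf=0$ for $l<j$, so the degree $j$ part of $n_if-n_kf$ is $y_jf$. These differences form a 1-cocycle with values in $\mf g_jf\cong\mf g_j/\mf p_{f,j}$.

By \eqref{eq:table}, this bundle is $Z_5$ for $j=2$, it is $(\mf{sl}(F)\otimes\mc O)/Z_1$ for $j=3$, and it is free for $j>3$. By \eqref{eq:cohZ}, we have $H^1(U_0,Z_5)=H_4(f)=0$ and $H^2(U_0,Z_1)=0$. So in every case the cocycle is a coboundary. After multiplying each $n_i$ on the left by the exponential of an element of degree $j$, the $n_if$ agree in degree $j$ as well.

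The process converges degree by degree. The limit is a section over $U_0$, so its coordinates lie in $R$. It satisfies the Pl\"ucker relations on $U_0$, hence over $R$.
\end{proof}

We call $w$ a \emph{higher structure map} for $I$. It can be viewed as a map from the restricted dual of $L$ to $R$, and it is our substitute for the map $w^{(1)}$ of \cite{GNW}.

\subsection{Behavior under linkage}
The root vector $e_7\wedge e_8\wedge e_9\in\mf g_1$ and the opposite root vector in $\mf g_{-1}$ determine a copy of $\SL_2$ acting on $L$. Together with $\mf{sl}(F)$, they generate the central extension of $\mf g$. The second vector kills $L_0$, while the first kills $e_1^*,\dots,e_6^*$ and sends $e_7^*$ to $e_8\wedge e_9$. So $e_1^*,\dots,e_6^*$ are fixed by this $\SL_2$, and $e_7^*,e_8^*,e_9^*$ are lowest weight vectors of weight $-1$. Put $(g_7,g_8,g_9)=(\xi_{89},\xi_{97},\xi_{78})$. Then an element of $\SL_2$ fixes the coordinates $f_1,\dots,f_6$, and acts by a single matrix on each of the pairs
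\begin{equation}\label{eq:pairs}
(f_7,g_7),\qquad(f_8,g_8),\qquad(f_9,g_9).
\end{equation}
We show next that this action is a tight double link, in the sense of Kustin and Miller \cite{KM}.

\begin{prop}\label{prop:link}
If some coordinate of $w$ is a unit, then $I$ is licci.
\end{prop}
\begin{proof}
Assume that $I$ is not licci, so that all ideals in its class are proper. Call an element $f+\xi+\cdots$ of $\widehat L(R)$ \emph{good} if it satisfies the Pl\"ucker relations, the ideal $(f)$ is in the class of $I$, and $\xi$ generates $H_2(f)$. Here $\xi$ is a cycle by \eqref{eq:plucker}. The element $w$ is good, and $\SL(F)$ preserves goodness.

Take a good element. After applying a general element of $\SL(F)$, we may assume that $\alpha=f_1,\dots,f_7$ is a regular sequence. By \eqref{eq:H2}, the link of $(f)$ is $J=(\alpha,g_7)$. Now apply a general element of $\SL_2$, and denote the new coordinates by primes. Then $\alpha'=f_1,\dots,f_6,f_7'$ is a regular sequence, and $J=(\alpha',g_7')$.

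Let $Q=R/(f_1,\dots,f_6)$, and let $J^{-1}$ be the inverse of $JQ$ in the total ring of fractions of $Q$. Since $(f)=(\alpha):J$, we have $(f)Q=f_7J^{-1}$. In $Q$, equation \eqref{eq:plucker} gives $f_7g_i=g_7f_i$ for $i=7,8,9$, and so $f_7f_i'=f_7'f_i$ by \eqref{eq:pairs}. Hence $(f')Q=f_7'J^{-1}$, which means that $(f')=(\alpha'):J$. Consequently $(\alpha'):(f')=(\alpha',g_7')$, so $\xi'$ generates $H_2(f')$ by \eqref{eq:H2}. The new element is therefore good.

By induction, for every $r$ there is a dense subset of $(\SL_2\times\SL(F))^r$ whose products $h$ make $hw$ good. The nine coordinates of $hw$ in degree zero depend polynomially on the factors of $h$, and on this dense subset they lie in $\NL(I)$. So they lie in $\NL(I)$ for every $h$ in the group generated by $\SL_2$ and $\SL(F)$. Since $L$ is irreducible, the translates of these nine coordinates span its restricted dual. Thus every coordinate of $w$ lies in the proper ideal $\NL(I)$.
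\end{proof}

\subsection{The associated bundle}
Wherever $w$ is nonzero, it defines a map to $\Gr$, and hence a family of $G$-bundles on $\mb P^1$. Let $\mc A$ be the adjoint bundle of this family.

\begin{prop}\label{prop:vanish}
$H^3(\mb A^1_{U_0},\mc A)=H^4(\mb A^1_{U_0},\mc A)=0$.
\end{prop}
\begin{proof}
By \S\ref{sec:bg-Gr}, the direct image of $\mc A$ under $\mb A^1_{U_0}\to U_0$ is a sheaf $\mc P$ equal to $\Ad(n_i)\mf p_f$ on $U_i$. Let $\mc P^j\subset\mc P$ consist of the sections with no components of degree less than $j$. These are vector bundles with union $\mc P$, and $\mc P^j/\mc P^{j+1}=\mf p_{f,j}$. Since $\mc P^4=0$, it is enough to show that $H^3$ and $H^4$ vanish for $\mc P^1/\mc P^3$, and for $\mf p_{f,j}$ with $j=3$ or $j\leq0$.

For $j<0$ the bundle is free, and for $j=3$ we use \eqref{eq:cohZ}. For $j=0$ and $p=3,4$, the table \eqref{eq:table} gives
\[
H^p(\mf p_{f,0})\cong H^{p-1}((F^*\otimes\mc O)/\mc Of)\cong H^p(\mc O)=0 .
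\]

It remains to consider the extension $0\to Z_6\to\mc P^1/\mc P^3\to Z_3\to0$. By \eqref{eq:cohZ} we have $H^3(Z_6)=H_3(f)=0$ and $H^4(Z_3)=0$. So we must show that the connecting map $H^3(Z_3)\to H^4(Z_6)$ is bijective. On $U_i$ the extension is split by $\eta\mapsto\eta+[a_i\wedge\xi,\eta]$. Two such splittings differ by a fixed nonzero multiple of $\eta\mapsto(a_i-a_k)\wedge\xi\wedge\eta$. Up to a nonzero scalar, the connecting map is thus multiplication by $\epsilon\xi$. Under \eqref{eq:cohZ} it becomes
\[
\xi\colon H_0(f)\to H_2(f),
\]
which is bijective because $I$ is Gorenstein.
\end{proof}

\section{Ideals of grade at most seven}\label{sec:seven}

We will use two standard facts. First, let $\mc V$ be a vector bundle on the complement of a closed set of codimension $n$ in a regular affine scheme. Then $H^p(\mc V)$ is finitely generated for $p\leq n-2$ \cite[Exp.~VIII]{SGA2}. Second, on a regular scheme, a $G$-bundle extends across a closed set of codimension at least two as soon as its adjoint bundle extends as a vector bundle. This holds because $\GL(\mf e)/G$ is affine.

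\subsection{$E_8$-bundles on a punctured spectrum}
We recall Kac's theorem \cite[\S\S2.3--2.4]{Kac}. Over an algebraically closed field of characteristic zero, a finite-dimensional Lie superalgebra with nondegenerate Killing form is an orthogonal direct sum of simple ideals. Each of these is either a simple Lie algebra or one of
\begin{equation}\label{eq:Kac}
\mf{sl}(a|b),\qquad\mf{osp}(a|2b),\qquad F(4),\qquad G(3).
\end{equation}
The superdimensions of the latter are $(a-b)^2-1$, $\frac12(a-2b)(a-2b-1)$, $8$, and $3$. None of them equals 248, since 249 is not a square and $21\cdot22<496<22\cdot23$.

\begin{prop}\label{prop:E8}
Let $(S,\mf q)$ be a regular local ring of dimension $r\geq9$ with punctured spectrum $T$, and let $\mc A$ be the adjoint bundle of a $G$-bundle on $T$. If $H^p(T,\mc A)=0$ for $3\leq p\leq r-4$, then $\mc A$ is free.
\end{prop}
\begin{proof}
As in Horrocks \cite{Horrocks}, we represent $\mc A$ by a complex. Let $M$ be the minimal free resolution of $\tau_{\leq2}R\Gamma(T,\mc A)$, indexed cohomologically. It is a finite complex because $S$ is regular, and $M|_T\simeq\mc A$. The cone of $M\to R\Gamma(T,\mc A)$ has $\mf q$-torsion cohomology, in degrees at least $r-3$. Since $R\Gamma_{\mf q}R\Gamma(T,\mc A)=0$, it follows that $H^p_{\mf q}(M)=0$ for $p<r-2$. If $M^j$ is the lowest nonzero term of $M$, then $H^{r+j}_{\mf q}(M)\neq0$ by minimality. Hence $M$ is concentrated in degrees $-2,\dots,2$.

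Let $C$ and $C'$ be tensor products of copies of $M$ and $M^*$, with $k$ factors between them. The local cohomology of $C^*\otimes C'$ vanishes in degrees less than $r-2k$. So the restriction map
\begin{equation}\label{eq:restrict}
\Hom_{D(S)}(C,C')\to\Hom_T(C|_T,C'|_T)
\end{equation}
is bijective for $k\leq3$ and injective for $k=4$.

The bracket of $\mc A$ therefore extends to a map $M\otimes M\to M$ in $D(S)$. This extension is antisymmetric ($k=3$) and satisfies the Jacobi identity ($k=4$). Its Killing form, defined with the categorical trace, gives a map $M\to M^*$. This is an isomorphism, because its inverse over $T$ extends ($k=2$).

From the bracket and the inverse of the Killing form we obtain an endomorphism $t$ of $M\otimes M$, given on a Lie algebra by $t(x\otimes y)=\sum[X_i,x]\otimes[X^i,y]$. The representation $\Sym^2\mf e$ has three summands, of dimensions 1, 3875, and 27000, on which $t$ acts by $-1$, $-\frac15$, and $\frac1{30}$. Writing $\sigma$ for the symmetry of $M\otimes M$, we conclude from \eqref{eq:restrict} with $k=4$ that
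\begin{equation}\label{eq:cubic}
(1+\sigma)(t+1)(t+\tfrac15)(t-\tfrac1{30})=0 .
\end{equation}

Now tensor with an algebraic closure of $S/\mf q$. This is a symmetric monoidal functor, so it turns $M$ into a Lie superalgebra $\mf a$ which has nondegenerate Killing form and satisfies \eqref{eq:cubic}. The odd part of $\mf a$ comes from $M^{\pm1}$, and its superdimension is $\operatorname{rank}\mc A=248$. If $x$ and $y$ were nonzero homogeneous elements of different simple ideals, we would have $t(x\otimes y)=0$ and $(1+\sigma)(x\otimes y)\neq0$, contradicting \eqref{eq:cubic}. So $\mf a$ is simple. It is not in the list \eqref{eq:Kac}, and hence $M^{-1}=M^1=0$. The differential of $M$ is then zero, and $\mc A\cong M^0|_T$.
\end{proof}

\subsection{Nonvanishing of the higher structure map}

\begin{thm}\label{thm:seven}
Let $I$ be a Gorenstein ideal of grade at most $7$ and deviation two in a regular local ring $R$. If $I$ is generically a complete intersection, then $I$ is licci.
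\end{thm}
\begin{proof}
Adjoining variables to both $R$ and $I$ preserves the hypotheses. So by Lemma~\ref{lem:section} we may assume that $\grade I=7$. Choose generators $f_1,\dots,f_9$ such that $\alpha=f_1,\dots,f_7$ is a regular sequence, and let $w$ be a higher structure map. By Proposition~\ref{prop:link}, it is enough to show that $w$ vanishes nowhere on $\Spec R$.

Suppose otherwise. Localizing at a generic point of the zero locus, we may assume that $w$ vanishes exactly at the maximal ideal $\mf m$. Note that $I\subseteq\mf m$. If $\dim R=7$, then $I$ is a complete intersection. After a change of basis we then have $f_8=f_9=0$, and $\xi_{89}$ is a unit by \eqref{eq:H2}, contrary to our assumption. Thus $n=\dim R\geq8$. Let $U$ be the punctured spectrum. We have a map $U\to\Gr$ and an adjoint bundle $\mc A$ on $\mb P^1_U$. We will show that its reflexive extension $\overline{\mc A}$ to $\mb P^1_R$ is locally free.

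\emph{Step 1: $H^p(\mb A^1_U,\mc A)=0$ for $3\leq p\leq n-3$.}
Choose $n-7$ elements of a regular system of parameters which form a regular sequence on $R/(\alpha)$. Modulo all of them, $I$ is Gorenstein and primary to the maximal ideal. Moreover $\xi$ still generates $H_2(f)$, by Lemma~\ref{lem:basechange} and \eqref{eq:H2}. So $w$ remains a higher structure map, and over this seven-dimensional quotient the assertion is Proposition~\ref{prop:vanish}.

We now restore the parameters one at a time. Suppose the assertion holds over $R/(x)$. By the long exact sequence, $x$ acts injectively on $H^p(\mb A^1_U,\mc A)$ for $4\leq p\leq n-3$, and surjectively for $p=3$. These modules are $\mf m$-torsion, and the one with $p=3$ is finitely generated over $R[s]$. So they all vanish.

\emph{Step 2: $\overline{\mc A}$ is locally free along $s=\infty$.}
Put $u=s^{-1}$ and $T=U\times\Spec\CC[u]$. The module $H^1(T,\mc A)$ is finitely generated, so its $u$-power torsion is killed by some $u^k$. If a section of $\mc A/u\mc A$ lifts to $\mc A/u^{k+1}\mc A$, then the obstruction to lifting it to $\mc A$ is $u^k$ times a $u$-power torsion class, which is zero. The formal trivialization at infinity thus provides 248 sections of $\mc A$ over $T$ which form a basis along $u=0$. As $R[u]$ is factorial, their determinant is an element of $R[u]$. Its constant term is invertible on $U$, hence in $R$. This proves the claim.

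\emph{Step 3: $\overline{\mc A}$ is locally free everywhere.}
By Step 2, it can fail to be locally free only at finitely many closed points $\mf q=(\mf m,\pi)$ of $\Spec R[s]$. Let $M=H^0(\mb A^1_U,\mc A)$. For each such point there are exact sequences
\[
0\to H^1_{(\pi)}(H^{p}_{\mf m}(M))\to H^{p+1}_{\mf q}(M)\to H^0_{(\pi)}(H^{p+1}_{\mf m}(M))\to0 .
\]
Let $3\leq p\leq n-3$. The right term vanishes by Step 1. The module $H^p_{\mf m}(M)$ is zero wherever $M$ is locally free, because $p<n$. So it is supported at finitely many closed points, and the left term vanishes too. Thus $\overline{\mc A}$ satisfies the hypotheses of Proposition~\ref{prop:E8} on the punctured spectrum of $R[s]_{\mf q}$, a ring of dimension $n+1\geq9$. We conclude that $M_{\mf q}$ is free.

The $G$-bundle therefore extends to $\mb P^1_R$. Its trivialization on each infinitesimal neighborhood of $s=\infty$ extends as well, since $G$ is affine and $R$ has depth at least two. So $U\to\Gr$ extends to a map $\Spec R\to\Gr$, which is given by some $w'\in\widehat L(R)$ having a unit coordinate. On $U$, the vectors $w$ and $w'$ differ by an invertible function, and this function is a unit of $R$. Hence $w$ does not vanish at $\mf m$, a contradiction.
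\end{proof}

\section{Conclusion}\label{sec:conclusion}

Gorenstein ideals of deviation two need not be licci, and by Corollary~\ref{cor:many} they already form uncountably many linkage classes in grade nine. A radical ideal in a regular ring is generically a complete intersection, so our two theorems have the following consequence.

\begin{thm*}
The smallest grade of a non-licci radical Gorenstein ideal of deviation two in a regular local $\CC$-algebra is either $8$ or $9$.
\end{thm*}

Two cases are not covered by our arguments. The first is grade eight, where the diagram is $E_{10}$. The proof of Theorem~\ref{thm:seven} depends on viewing the homogeneous space as a moduli space of bundles with a finite-dimensional structure group, and we have no such description beyond affine type.

The second concerns ideals which are not generically complete intersections. All of \S\ref{sec:HSM} applies to them. The hypothesis was needed only to exclude a zero of $w$ at a minimal prime of $I$. At such a prime, Proposition~\ref{prop:E8} would be required in dimension eight, and there \eqref{eq:restrict} no longer guarantees the Jacobi identity.

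\end{document}
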